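\documentclass[letterpaper,DIV=13]{scrartcl}
\usepackage{amssymb,amsthm,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Mean-Field Critical Behavior of Quantum Spin Systems\\ in a Random External Field above Six Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We study qubits on $\zz^d$ in an i.i.d.\ random magnetic field, coupled by a ferromagnetic Ising interaction of large but finite range. For $d\ge7$ and weak symmetric disorder, we prove that the model has a critical point at which the pressure scales to the Landau form of the mean-field variational formula. In particular, the magnetization is continuous at this point, the critical isotherm is $M\sim h^{1/3}$, and the equation of state is asymptotically of Curie--Weiss type. The result includes the classical random-field Ising model, whose upper critical dimension is predicted to be six. The proof is a renormalization group argument with growing blocks, in which rare regions of strong disorder are set aside until thermal fluctuations have smoothed them.

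\section{Introduction}

The phases of the random-field Ising model are by now well understood. As predicted by Imry and Ma \cite{IM75}, the random field destroys ferromagnetic order in two dimensions \cite{AW90}, also in quantum systems \cite{AGL12}, while order survives weak disorder for $d\ge3$ \cite{BK88,DZ24,DLX24}. The transition itself has mainly been accessible in mean-field models. For classical spins one knows the free energy and the critical fluctuations \cite{AP91}. For quantum spins, Manai \cite{Ma25} recently derived a variational formula for general mean-field Hamiltonians in a random field; see \cite{DK89} for earlier work. Such formulas also describe lattice systems when the range of the interaction is sent to infinity first \cite{LP66}. That limit says nothing about critical behavior at a fixed range.

This leaves the question which motivates the mean-field models in the first place: do they describe the transition of a lattice system in high dimensions? Without disorder the answer is yes for $d>4$ \cite{Ai82,AF86,Sa07}. With a random field, the threshold is predicted to move to $d=6$ \cite{IM75,AIM76,PS79}. The supersymmetric identity behind this prediction has been made rigorous \cite{KLP84}, but it concerns a formal replacement of the Gibbs measure. The tools used for pure ferromagnets, namely reflection positivity and the Griffiths and Lebowitz inequalities, fail for fields of both signs. To our knowledge, no critical exponent has been determined rigorously for a finite-range random-field Ising model on $\zz^d$, classical or quantum. In this work we prove the predicted equation of state for spread-out models in all dimensions $d\ge7$.

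We use Gaussian block spins and a splitting into small and large fields, as in Gaw\k{e}dzki--Kupiainen \cite{GK85} and Balaban \cite{Ba95}. Carrying regions of atypical disorder along the flow is the strategy of Bricmont and Kupiainen \cite{BK88}, and positive polymer weights for continuous spins in a random field appear in \cite{Ku99}. Three choices adapt these ideas to a critical point. First, the block size grows as a small power of the current scale, as in the multiscale analysis of localization \cite{FS83,vDK89}, so that crude estimates suffice almost everywhere. Second, a rare region is kept as a bounded factor in the density until its effect on the block spins has become smooth and small. Third, the dependence on the temperature is followed through exact finite-volume densities, so the expansions are never differentiated in the temperature.

We now define the model. Each site $x$ of a $d$-dimensional discrete torus $\TT$ carries $N$ qubits with Pauli vectors $\boldsymbol\sigma(x,i)$ and magnetization $M_x=\frac1N\sum_i\sigma_3(x,i)$. Let $\Theta=1+\Delta/(4d)$ be the kernel of the lazy random walk and put $J=\Theta^2$. The Hamiltonian is
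\begin{equation}\label{eq:H}
H=-\frac N2\sum_{x,y}J_{xy}M_xM_y-\sum_{x,i}\langle\mathbf b(x,i),\boldsymbol\sigma(x,i)\rangle-h\sum_{x,i}\sigma_3(x,i).
\end{equation}
The $\mathbf b(x,i)$ are i.i.d.\ copies of a random vector $\mathfrak b\in\rr^3$ whose law is invariant under $\mathfrak b_3\mapsto-\mathfrak b_3$. A constant transverse field is allowed, and $\mathfrak b_1=\mathfrak b_2=0$ gives the classical model. A single site is the quantum Curie--Weiss model in a random field from \cite{Ma25}. If $N$ is a $d$-th power, we may arrange the qubits of a site in a cube and obtain a finite-range model with one qubit per lattice point. The number $N$ stays fixed. The quenched pressure and the magnetization are
\[
p(\beta,h)=\lim_{|\TT|\to\infty}\frac1{N|\TT|}\,\E\log\tr e^{-\beta H},\qquad M(\beta,h)=\beta^{-1}\partial_h^+p(\beta,h).
\]
The limit exists by the usual subadditivity argument.

\begin{theorem}\label{thm:main}
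Let $d\ge7$. There are $b_*>0$ and $N_*<\infty$, depending only on $d$, with the following property. If $|\mathfrak b|\le b_*$ almost surely and $N\ge N_*$, then there exist $\beta_c,a_c,g_c>0$ such that for all $t,h\in\rr$
\begin{equation}\label{eq:main}
\lim_{\varepsilon\downarrow0}\frac{p(\beta_c+\varepsilon^2t,\varepsilon^3h)-p(\beta_c+\varepsilon^2t,0)}{\varepsilon^4}=\mathcal L(t,h)-\mathcal L(t,0),
\end{equation}
where $\mathcal L(t,h)=\max_{m\in\rr}\big(hm+\frac12a_ctm^2-g_cm^4\big)$. In particular, for $h>0$ the quantity $\beta_c\,\varepsilon^{-1}M(\beta_c+\varepsilon^2t,\varepsilon^3h)$ converges to the positive solution $m$ of $4g_cm^3-a_ctm=h$.
\end{theorem}

The effective action is introduced in Section~\ref{sec:eff} and the theorem is proved in Section~\ref{sec:proof}. We first add some remarks.
\begin{enumerate}
\item Taking $t=0$ gives the critical isotherm $M(\beta_c,h)\sim\beta_c^{-1}(h/4g_c)^{1/3}$ as $h\downarrow0$. Since $M$ increases in $h$, we also get $M(\beta,0)=O(|\beta-\beta_c|^{1/2})$. Thus the spontaneous magnetization is continuous and vanishes at $\beta_c$, and the susceptibility is infinite there.
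\item Let $\Lambda(v)=\E\log2\cosh|\beta\mathfrak b+v\mathbf e_3|$ be the one-qubit pressure, as in \cite{Ma25}. The proof shows that, as $N\to\infty$, the constants $\beta_c,a_c,g_c$ converge to the critical point and the Landau coefficients of the mean-field functional $v^2/(2\beta)-\Lambda(v)$. The bound $b_*$ does not depend on $N$.
\item The restriction $d\ge7$ has its expected origin. A blocking step with factor $L$ multiplies the effective random field by $L^{3-d/2}$, see \eqref{eq:six}.
\item The theorem concerns the joint limit in temperature and field. We do not prove a matching lower bound on the spontaneous magnetization, or the exponent of the zero-field susceptibility; both require sending $h\downarrow0$ first. The nearest-neighbor model and $d=6$ are not covered.
\end{enumerate}

\section{Block Spins and the Effective Action}\label{sec:eff}

Rotate each qubit about the third axis so that its transverse field becomes $\Gamma\sigma_1$ with $\Gamma\ge0$. Then $\tr e^{-\beta H}$ is an integral over periodic paths $[0,1]\to\{\pm1\}$, one for each qubit, with weight $\beta\Gamma$ for each jump \cite{CKP91}. Split $M_x$ into its time average and a remainder $\delta M_x$, and linearize the interaction of the time averages by a Gaussian integral. Up to a factor independent of $h$,
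\begin{equation}\label{eq:HS}
\tr e^{-\beta H}\propto e^{-N\beta h^2|\TT|/2}\int\rho_0(\phi)\,e^{Nh\sum_x\phi_x}\,d\phi,\qquad
\rho_0(\phi)=e^{-N\sum_x[\phi_x^2/(2\beta)-\Lambda_x(v_x)]}\,\mathcal Q(v).
\end{equation}
Here $v=\Theta\phi$ and $\Lambda_x(v)=\frac1N\sum_i\log2\cosh|\beta\mathbf b(x,i)+v\mathbf e_3|$. The factor $\mathcal Q(v)$ is the average of $\exp(\frac{\beta N}2\sum_x\|(\Theta\,\delta M)_x\|^2_{L^2[0,1]})$ over independent paths in the fields $\beta\mathbf b(x,i)+v_x\mathbf e_3$. In the classical case $\mathcal Q=1$. Let $\mathcal U$ be the complex domain $|\operatorname{Im}v_x|<\frac1{10}$, $|\beta-1|<\frac1{10}$. Distances are taken in the maximum norm. The three lemmas of this section are proved in the appendix.

\begin{lemma}\label{lem:quantum}
Given $\vartheta>0$, let $b_*$ be small enough. Then, for all $N$, $\mathcal Q=\sum_{X\subset\TT}z(X)$, where $z(X)$ depends only on $\beta$ and on $v_x,\mathbf b(x,\cdot)$ for $x\in X$. It is analytic on $\mathcal U$, satisfies $|z(X)|\le\vartheta^{|X|}$, and factorizes over parts at distance greater than $2$.
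\end{lemma}

We next fix the scales. Put $\ell_0=N^{1/(d-4)}$, let $L_k$ be the largest odd integer below $\ell_k^\alpha$, and set $\ell_{k+1}=L_k\ell_k$. At each level $k$ define
\[
n=\ell/\ell_0,\quad\kappa=\ell^{d-4},\quad\eta=\ell^{-1/10},\quad w=\lceil(\log\ell)^A\rceil,\quad\lambda=1/w,\quad s=w^3,\quad r=w^{10}.
\]
We usually drop the index $k$ and use primes for level $k+1$. The constants $C,c$ and those hidden in $\lesssim$ depend only on $d$. We choose $\alpha$ so small that each of the finitely many powers $L^C$ below is at most $\eta^{-1/1000}$. We then choose $A$ so large that $w/w'$ is a small constant. Finally we take $N$ large, so that in particular $r^C\le L^{1/1000}$. Note that $\kappa\ge\eta^{-30}$.

The sites of the torus $\TT_k$ are cells of $n_k^d$ sites of $\TT$. A site $z\in\TT_{k+1}$ is identified with a block $B_z$ of $L_k^d$ sites of $\TT_k$. We only use levels at which $\TT_k$ has side at least $L_k$. If $y$ has density $\rho_k$, then $\rho_{k+1}$ is the density of
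\begin{equation}\label{eq:block}
\phi'_z=L\,\bar y_z+(\kappa')^{-1/2}\,\mathcal N_z ,
\end{equation}
where $\bar y_z$ is the average over $B_z$ and the $\mathcal N_z$ are independent standard Gaussians.

The leading part of $-\log\rho_k$ is explicit. For $a\in[\frac12,2]$ and a level-$k$ field $\phi$, let $\Phi$ be the field on the original lattice which minimizes $n^{2-d}\langle\Phi,(1-J)\Phi\rangle+a^{-1}\sum_x(\phi_x-\bar\Phi_x)^2$, where $\bar\Phi_x$ is the cell average. Put
\[
q_x(\phi)=\frac{n^{2-d}}2\sum_{i\in x}\sum_jJ_{ij}(\Phi_i-\Phi_j)^2+\frac{(\phi_x-\bar\Phi_x)^2}a,\qquad f^j_x(\phi)=n^{-d}\sum_{i\in x}(\Theta\Phi)_i^j\quad(j=1,2,4).
\]
At level $0$ we take $a=0$ and $\Phi=\phi$, and omit the last term of $q_x$. To make these functions local, we first replace $\phi$ by the constant $\phi_x$ outside the ball of radius $s$ about $x$. We call a local quantity \emph{tiny} if it is at most $e^{-3w^2}$ times one plus the sum of the squares of its variables. For $|Z-1|\le\frac13$ let
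\[
Q_z(y)=\frac Z2\sum_{x\in B_z}q_x(y)+\frac12k_z(y),\qquad k_z(y)=L^{d-2}(\phi'_z/L-\bar y_z)^2,\qquad a'=Z+aL^{-2}.
\]

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item We have $q_x^{1/2}\lesssim\sum_ye^{-c|x-y|}|\phi_y-\phi_x|$, $\;|f^j_x|^{1/j}\lesssim\sum_ye^{-c|x-y|}|\phi_y|$ and $(\phi_x-f_x^1)^2\lesssim q_x$. If $\phi\equiv m$, then $f^j_x=m^j$. For neighbors, $(\phi_x-\phi_y)^2\lesssim q_x+q_y$ up to a tiny error.
\item There is a linear map $\phi'\mapsto\zeta$ of range $s'$ which sends the constant $m$ to $m/L$. On $B_z$, the quantities $L|\zeta|$, $L^2|\nabla\zeta|$ and $L^{5/2}|\nabla^2\zeta|$ are $\lesssim\sum_{z'}e^{-c|z-z'|}|\phi'_{z'}|$. Up to tiny errors, $\zeta$ is the critical point of $\sum_zQ_z$ and $Q_z(\zeta)=\frac Z2L^{d-4}q'_z(\phi')$. For $|\phi'|\le1$ we likewise have $\sum_{x\in B_z}f^j_x(\zeta)=L^{d-j}f'^{\,j}_z(\phi')$.
\item The Hessian $\mathcal A$ of $\sum_zQ_z$ satisfies $cL^{-2}\le\mathcal A\le C$. There is a symmetric matrix $c\le T\le CL$ of range $Ls'$ such that $T\mathcal AT-1$ has tiny entries.
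\end{enumerate}
\end{lemma}

All non-perturbative effects are collected in a polymer gas. A \emph{gas} of range $r_0$ is a family of functions $K(X)\ge0$ of the field, indexed by sets of sites, with $K(\emptyset)=1$. We require that $K(X)$ depends only on the field within distance $r_0$ of $X$, and that $K(X\cup Y)=K(X)K(Y)$ if $\dist(X,Y)>r_0$. The gas has \emph{site bounds} $p_x$ if $K(X)\le\prod_{x\in X}p_x$. Let $\Bad=\{x:|\phi_x|>\eta\}$. Sums of the form $\sum_{X\supset\Bad}K(X)$ are preserved by two operations.
\begin{enumerate}
\item[(a)] Multiplication by $\sum_X\tilde K(X)$ for another gas. The new weight of $X$ is the sum of $K(X_1)\tilde K(X_2)$ over $X_1\cup X_2=X$ with $X_1\supset X\cap\Bad$. The new site bounds are $p_x+\tilde p_x+p_x\tilde p_x$. In particular, a bounded local term $W_x$ in the exponent can be \emph{moved into the gas}, by writing $e^{-W_x}\propto1+(e^{\sup|W_x|-W_x}-1)$.
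\item[(b)] Multiplication by $e^{-\sum_xE_x}$, where $E_x$ is local and vanishes unless $\dist(x,\Bad)\le r_0$. Here we multiply $K(X)$ by the factors with $\dist(x,X\cap\Bad)\le r_0$.
\end{enumerate}

\begin{lemma}\label{lem:extract}
Let $z(X,\cD)$ be real functions of the field, indexed by pairs of sets, which are local and factorize at range $r_0\ge2$ in the above sense. Assume $z(\emptyset,\emptyset)=1$, $z(X,\cD)\ge0$ for $\cD\ne\emptyset$, and $|z(X,\cD)|\le\vartheta^{|X|}\prod_{x\in\cD}p_x$ with $\vartheta\le c\,r_0^{-100d}$.
\begin{enumerate}
\item For all $Y$, $\log\sum_{X\subset Y}z(X,\emptyset)=\sum_{S\subset Y}I_S$. The sum runs over $r_0$-connected sets, $|I_S|\le\vartheta^{|S|/2}$, and $I_S$ is an analytic function of the $z(X,\emptyset)$ with $X\subset S$.
\item For $\mathcal B=\Bad$ or $\mathcal B=\emptyset$, up to a constant factor,
\[
\sum_{\cD\supset\mathcal B}\sum_Xz(X,\cD)\propto\exp\Big(\sum_{|S|\le w^2}I_S\Big)\sum_{X\supset\mathcal B}K(X),
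\]
where $K$ is a gas of range $20w^2r_0$ with site bounds $4p_x+e^{-w^2}1_{x\notin\mathcal B}$.
\end{enumerate}
\end{lemma}

For a smooth function $F$ of a field, let $|\nabla^iF|$ be the norm of its $i$-th derivative as a multilinear form for the maximum norm. Put
\[
\|F\|_j=\max_{i\le j}\eta^i\sup|\nabla^iF|,\qquad\|F\|=\|F\|_{j_*},\qquad j_*=100d.
\]
For functions of $\phi'$ we use $\eta'$ in place of $\eta$. The constants in the chain rule for these norms do not depend on the number of variables. We truncate fields by $\phi^\flat_x=\phi_x\psi(|\phi_x|/\eta)$, where $0\le\psi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

\begin{definition}\label{def:reg}
Let $G=\{x:\dist(x,\Bad)>4s\}$. The density $\rho_k$ is \emph{regular} with non-random parameters $a,Z,\mu,g$ if
\[
\rho_k(\phi)\propto e^{-\kappa\sum_x(u_x+R_x)}\sum_{X\supset\Bad}K(X),\qquad
u_x=\begin{cases}\frac Z2q_x+\frac\mu2f^2_x+gf^4_x,&x\in G,\\ \lambda\,(q_x+\eta^2\phi_x^21_{x\in\Bad}),&x\notin G,\end{cases}
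\]
and the following hold.
\begin{enumerate}
\item $R_x$ is smooth, has range $r$, vanishes at $\phi=0$ and satisfies $\|R_x\|\le\eta^5$.
\item $K$ is a gas of range $r$ with site bounds $e^{-w+\nu_x}$. The numbers $\nu_x\in\{0\}\cup[1,\ell^d-\ell^{d-1}]$ do not depend on $\phi$. Sites with $\nu_x>0$ are called \emph{marked}.
\item $R_x$, $K(X)$ and $\nu_x$ depend only on the random fields in cells within distance $r$, and not on the size of the torus. They are covariant under lattice symmetries and under $(\phi,b_3)\mapsto(-\phi,-b_3)$.
\end{enumerate}
\end{definition}

All constructions below are local and make no asymmetric choices, so they preserve the third property.

On $\mathcal U$ we have $\Lambda_x(v)=\log2\cosh v+O(b_*)$, and $\Lambda=\E\Lambda_x$ is even. Hence
\[
V(v):=\frac{v^2}{2\beta}-\Lambda(v)+\Lambda(0)=\frac{\mu_0}2v^2+g_0v^4+O(v^6),\qquad V(v)\ge\frac{\mu_0}2v^2+c\min(v^2,v^4),
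\]
where $\mu_0=\beta^{-1}-1+O(b_*)$ and $g_0=\frac1{12}+O(b_*)$, with errors analytic in $\beta$.

\begin{proposition}\label{prop:init}
If $|\mu_0|\le\eta_0^{2.05}$, then $\rho_0$ is regular with parameters $0,\beta^{-1},\mu_0,g_0$. A site is marked with probability at most $e^{-w_0}$.
\end{proposition}

\begin{proof}
With $\delta_x=\Lambda-\Lambda_x$, the exponent of $\rho_0$ in \eqref{eq:HS} equals $-N\sum_x(\frac1{2\beta}q_x+V(v_x)+\delta_x(v_x))$ up to a constant. Mark $x$ if $|\delta_x|>\eta^6$ at some point of $\mathcal U$ with $|\operatorname{Re}v|\le1$. Hoeffding's inequality on a net of mesh $\eta^7$ gives the probability bound, since $N\eta^{12}\ge\eta^{-18}$. At marked sites we move $N\delta_x=O(N)$ into the gas.

Expand $\mathcal Q$ by Lemmas~\ref{lem:quantum} and~\ref{lem:extract} with $\mathcal B=\emptyset$. Let $R_x$ be the function
\[
V(v_x)-\frac{\mu_0}2v_x^2-g_0v_x^4+1_{\nu_x=0}\,\delta_x(v_x)-\frac1N\sum_{S\ni x,\,|S|\le w^2}\frac{I_S}{|S|},
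\]
evaluated at $\phi^\flat$, minus its value at $0$. By Cauchy's estimates, $R_x$ and $\partial_\beta R_x$ have norm $O(\eta^6)$.

The rest of the exponent is $-N\sum_{x\notin G}E_x$ with $E_x\ge-\eta^{4.05}$. At a bad site, $(v_x-\phi_x)^2\lesssim q_x$ gives $q_x+\min(v_x^2,v_x^4)\gtrsim\eta^2\phi_x^2$, so $E_x\gtrsim\eta^4$ there. Operation (b), applied to the gas $1_{X\subset\Bad}$, therefore gives site bounds $e^{-w^2}$. We combine the gases by (a).
\end{proof}

\section{Proof of Theorem~\ref{thm:main} via Renormalization with Growing Blocks}\label{sec:proof}

The first three subsections prove the following deterministic statement. Section~\ref{sec:marks} shows that marks stay rare, and Section~\ref{sec:tune} locates the critical point.

\begin{proposition}\label{prop:step}
Let $\rho$ be regular with $|Z-1|\le\frac14$, $\frac1{24}\le g\le\frac16$ and $|\mu|\le\eta^{2.05}$. Then $\rho'$ is regular, and
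\begin{equation}\label{eq:flow}
Z'=Z+O(r^C\eta^3),\qquad\mu'=L^2\big(\mu+O(r^C\eta^3)\big),\qquad g'=g+O(r^C\eta).
\end{equation}
\end{proposition}

Since $\sum_kr_k^C\eta_k$ is small, the conditions on $Z$ and $g$ persist along the flow.

\subsection{Stability by a Convexity Argument}

We first remove from $\E R_x$ the parts which do not contract. This function is even; let $\mathsf B_x$ be its quadratic Taylor term. Choose $\mu_1$ so that $\mathsf B_x-\frac{\mu_1}2f^2_x$ vanishes on constants. The sum of these forms is translation invariant, so it equals $\sum_{x,y}\mathsf b(x-y)(\phi_x-\phi_y)^2$ for a kernel $\mathsf b$ with the lattice symmetries. Choose $Z_1$ so that
\[
\tilde{\mathsf B}_x=\sum_y\mathsf b(x-y)(\phi_x-\phi_y)^2-\tfrac12Z_1q_x
\]
vanishes on affine fields. Choose $g_1$ so that the quartic term of $\E R_x-g_1f^4_x$ vanishes on constants. Then $\mu_1,Z_1=O(r^C\eta^3)$ and $g_1=O(r^C\eta)$.

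We add $Z_1,\mu_1,g_1$ to $Z,\mu,g$, keeping the names, and replace $R_x$ by
\[
\tilde R_x=R_x+(\tilde{\mathsf B}_x-\mathsf B_x-g_1f^4_x)(\phi^\flat),\qquad\|\tilde R_x\|\le r^C\eta^5 .
\]
The action becomes $\sum_x(u_x+\tilde R_x+E_x)$, where $E_x=O(r^C\eta^5)$ vanishes for $x\in G$. The new parameters will be $a'$, $Z'=Z$, $\mu'=L^2\mu$ and $g'=g$, in agreement with \eqref{eq:flow}.

We write $y$ for the field to be integrated out. The sets $\Bad,G$ refer to $y$, and $\Bad',G'$ refer to $\phi'$. Substitute $y=\zeta+\xi$ with $\xi=\kappa^{-1/2}T\omega$, and put
\[
\V^0_z=\sum_{x\in B_z}\big(\tfrac\mu2f^2_x+gf^4_x\big)(y^\flat),\qquad\V_z=\V_z^0+\sum_{x\in B_z}\tilde R_x,\qquad\mathcal E_z=\sum_{x\in B_z}(u_x+\tilde R_x+E_x)+\tfrac12k_z .
\]
The exponent in the integral for $\rho'$ is $-\kappa\sum_z\mathcal E_z$. By Lemma~\ref{lem:gauss}, $\sum_z(Q_z(y)-Q_z(\zeta))=|\omega|^2/(2\kappa)+\sum_z\tau_z$ with tiny $\tau_z$. Hence
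\begin{equation}\label{eq:split}
\sum_z\mathcal E_z=L^{d-4}\sum_zu_z'+\frac{|\omega|^2}{2\kappa}+\sum_z\big(\V_z(y)-\V^0_z(\zeta)+\Delta_z\big),
\end{equation}
where
\[
\Delta_z=\big[\mathcal E_z-Q_z(y)-\V_z(y)\big]+\big[Q_z(\zeta)+\V^0_z(\zeta)-L^{d-4}u'_z\big]+\tau_z .
\]
From now on, distances between blocks are measured in $\TT_{k+1}$. The term $\Delta_z$ has range at most $r_1:=w^4$. Call a site \emph{huge} if $|\omega_x|>\kappa^{1/2}\eta^{5/4}$. If there is no huge site and no point of $\Bad'$ within distance $r_1$ of $z$, then $|y|<\eta$ near $B_z$ and $\Delta_z$ is tiny. The next lemma treats the remaining blocks.

\begin{lemma}\label{lem:stab}
Let $\cZ$ be a set of blocks which contains all huge sites and all points of $\Bad'$ within distance $10r_1$ of $\cZ$. Suppose that $\omega$ vanishes beyond distance $2r_1$ from $\cZ$, and let $\Omega$ be the $5r_1$-neighborhood of $\cZ$. Then
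\[
\frac{|\omega|^2}{2\kappa}+\sum_{z\in\Omega}\Delta_z\ge L^{-4}\frac{|\omega|^2}\kappa+\lambda'\eta'^4|\Bad'\cap\cZ|-L^C\eta^{4.05}|\cZ| .
\]
\end{lemma}

\begin{proof}
All sums are restricted to $\Omega$. Let $\mathcal C=\Omega\setminus G'$, let $\mathcal F$ be the set of blocks at distance greater than $3s'+1$ from $\Bad'$, and put $\cX=L^{-2}\sum_x\xi_x^2$ and
\[
\cR=\sum_{x\notin G}u_x+\sum_{z\in\mathcal C}\Big[k_z(y)+\sum_{x\in G\cap B_z}(q_x+f^4_x)(y)\Big]+\sum_{z\in\mathcal F}\Big[L^{d-2}\bar\xi_z^{\,2}+\sum_{x\in G\cap B_z}q_x(\xi)\Big].
\]
We suppress errors $L^C\eta^{4.05}|\cZ|$. These cover $\tilde R_x$, $E_x$ and all terms containing $\mu$. We also suppress tiny errors. They can be absorbed, because $\cR$ controls $\sum_{\Bad}y_x^2$, $\sum_{\Bad'}\phi_z'^2$ and $\cX$ up to powers of $\ell$.

\emph{Step 1.} We show that
\begin{equation}\label{eq:R1}
\sum_{z\in\mathcal C}\big(Q_z(y)+Q_z(\zeta)\big)+\cX\lesssim w\cR .
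\end{equation}
The bound on $\sum_{\mathcal C}Q_z(y)$ holds by definition. The Poincar\'e inequality gives $L^{-2}\sum_{B_z}(y_x-\phi'_z/L)^2\lesssim Q_z(y)$, and $L^{d-4}(\phi'_z-\phi'_{z'})^2\lesssim Q_z(y)+Q_{z'}(y)$ for neighbors. Apply Lemma~\ref{lem:gauss} to $\phi'-\phi'_z$. It follows that the blocks outside $\mathcal F$ contribute $\lesssim\sum_{\mathcal C}Q_z(y)$ to \eqref{eq:R1}.

At distance greater than $s'+1$ from $\Bad'$ we have $|\zeta|\lesssim\eta/L$ and $(q_x+f^4_x)(\zeta)\lesssim\eta^2L^{-4}$. A bad site there has $|\xi_x|\ge\eta/2$. Therefore
\begin{equation}\label{eq:hole}
{\sum_{x\notin G}}'\,(q_x+f^4_x)(\zeta)\lesssim r^dL^{-2}\cX,
\end{equation}
where the prime restricts the sum to blocks at distance greater than $s'+2$ from $\Bad'$. Using $q_x(\xi)\le2q_x(y)+2q_x(\zeta)$ for $x\notin G$, we obtain
\[
\sum_{z\in\mathcal F}\Big[L^{d-2}\bar\xi_z^{\,2}+\sum_{x\in B_z}q_x(\xi)\Big]\lesssim w\cR+r^dL^{-2}\cX .
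\]
By the Poincar\'e and triangle inequalities, the left side and $\sum_{\mathcal C}Q_z(y)$ bound the contribution of $\mathcal F$ to \eqref{eq:R1}. The last term is absorbed.

\emph{Step 2.} We show that
\begin{equation}\label{eq:R2}
L^{d-4}\eta'^2\sum_{z\in\Bad'}\phi_z'^2\lesssim\cR .
\end{equation}
Let $z\in\Bad'$ and $m=|\phi'_z|/L>\eta'/L$. The blocks with $Q_z(y)\ge cL^{d-2}m^2$ contribute $\lesssim\eta'^2w\cR$. In any other block, at least half of the sites have $|y_x|,|f^1_x|\ge m/2$. Each such site accounts for an amount $\gtrsim m^2\eta'^2L^{-2}$ of $\cR$. Indeed, if $x\in G$, then $f^4_x\ge m^4/16$. If $x$ is bad, then $u_x\ge\lambda\eta^2m^2/4$. Otherwise $m\le2\eta$, and we give $x$ a share $\lambda\eta^4r^{-d}$ of the term of a nearby bad site.

\emph{Step 3.} Since $\xi$ vanishes near the boundary of $\Omega$, the left side of the lemma equals
\[
\sum_z(\mathcal E_z-L^{d-4}u'_z)+\sum_z\big(\V^0_z(\zeta)-\V_z(y)\big).
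\]
The second sum is $O(\eta^3\sum|\xi_x|)$, hence $O(\eta L^2\cX)$ up to a suppressed error. By convexity of $f^4_x$ and \eqref{eq:hole}, the quartic terms of $\mathcal E_z$ with $z\in G'$ dominate those of $L^{d-4}u'_z$, up to $O((\eta L^2+r^dL^{-2})\cX)$. By \eqref{eq:R1}, these errors are a small fraction of $\cR$.

For the quadratic terms, choose a function $0\le\chi\le1$ on the sites with Lipschitz constant $C/(Ls')$. We take $\chi=0$ on blocks within distance $2s'$ of $\Bad'$ and $\chi=1$ beyond distance $3s'$. Denote by $q_x(\cdot,\cdot)$ the bilinear form of $q_x$. For $x\in G$ write
\[
q_x(y)=\chi_x\big[q_x(\zeta)+2q_x(\zeta,\xi)\big]+\chi_xq_x(\xi)+(1-\chi_x)q_x(y).
\]
Do the same for $k_z$, with the value of $\chi$ at the center of $B_z$. For $x\notin G$ we add the first summand by hand. It is at most $\chi_x(L^{-1}q_x(y)+Lq_x(\zeta))$, so by \eqref{eq:hole} this costs $O(r^CL^{-1}\cR)$.

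The cross terms would sum to zero if $\chi$ were placed inside, because $\zeta$ is a critical point. By Lemma~\ref{lem:gauss} and the Cauchy--Schwarz inequality, moving $\chi$ inside costs
\[
\lesssim\frac1{s'}\Big(\sum_{z\in\mathcal C}Q_z(\zeta)+\cX\Big)\lesssim\frac w{s'}\,\cR .
\]
For $z\in G'$, the term $Q_z(\zeta)$ cancels the quadratic part of $L^{d-4}u'_z$. For $z\in\mathcal C$ we use $q_x(\zeta)+q_x(\xi)\ge q_x(y)/2$, and likewise for $k_z$. What remains is at least $c\cR-L^{d-4}\sum_{\mathcal C}u'_z$. The last term is $O(w/w')\cR$ by \eqref{eq:R1} and \eqref{eq:R2}, so we keep $c\cR/2$. The lemma follows from these two bounds and $\sum\xi_x^2\gtrsim|\omega|^2/\kappa$.
\end{proof}

\subsection{Smooth Perturbations via Langevin Dynamics}

Let $Y$ be a set of at most $L^{2d}$ blocks and $\V_Y=\sum_{z\in Y}\V_z$. Let $e^{-F^0(Y)}$ be the average of $e^{-\kappa\V_Y(y)}$ over a standard Gaussian $\omega$, and let $\langle\cdot\rangle$ be the corresponding tilted average. In the next lemma we regard these as functions of an arbitrary field $\zeta$. We use the dynamical representation of a convex Gibbs measure, as in \cite{FuSp97}.

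\begin{lemma}\label{lem:smooth}
Let $O$ and $\mathcal H>0$ be functions of at most $L^{4d}$ of the variables $y_x$, with $|\log\mathcal H|\le L^C$. Put $W=-\log\langle\mathcal H\rangle$.
\begin{enumerate}
\item For $j<j_*$ we have $\|\langle O\rangle\|_j\lesssim\|O\|_j$ and $\|\langle O\rangle-O\|_j\le L^C\eta^2\|O\|_{j+1}$.
\item $\|F^0(Y)-\kappa\V_Y\|_{j_*-1}\le\kappa L^C\eta^6$ and $\|F^0(Y)-\kappa\V^0_Y\|\le\kappa|Y|L^dr^C\eta^5$.
\item $|\nabla^jW|\le(\kappa L^C)^{j/2}$ for $1\le j\le5j_*$. Suppose that $\log\mathcal H$ is changed by at most $e^{-w/3}$ outside an event of probability $e^{-\sqrt\kappa}$, and by at most $L^C$ on it. Then $W$ and these derivatives change by at most $e^{-w/4}$.
\item If $|\nabla^j\log\mathcal H|\le D^j$ for $1\le j<j_*$, where $D\ge1/\eta$, then $|\nabla^jW|\le(CD)^j$ for these $j$, and $|\nabla^{j_*}W|\le\kappa^{2/3}(CD)^{j_*}$.
\end{enumerate}
\end{lemma}

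\begin{proof}
The tilted law of $\xi$ is the invariant law of
\[
d\xi_t=-\big(\xi_t+T^2\nabla\V_Y(\zeta+\xi_t)\big)\,dt+(2/\kappa)^{1/2}\,T\,dB_t .
\]
Write the stationary solution as $\xi^0+\Psi$, where $\xi^0$ is the stationary solution for $\V_Y=0$. Then
\[
\Psi_t=-\int_{-\infty}^te^{t'-t}\,T^2\nabla\V_Y(\zeta+\xi^0_{t'}+\Psi_{t'})\,dt' .
\]
Since $\|\V_Y\|\le L^C\eta^4$, the right side is a contraction on bounded paths with constant $L^C\eta^2$. Differentiating the fixed point equation in $\zeta$ gives $\|\Psi_0\|_{j_*-1}\le L^C\eta^3$ for every realization. The maximum of $|\xi^0_0|$ over the relevant sites has mean at most $L^C\kappa^{-1/2}\le\eta^3$. Now $\langle O\rangle$ is the mean of $O(\zeta+\xi^0_0+\Psi_0)$. The chain rule gives the first assertion, and the fourth for $j<j_*$.

For the second assertion, apply the first to $\nabla F^0=\kappa\langle\nabla\V_Y\rangle$. For the top derivative, treat $\V^0_Y$ and $\V_Y-\V^0_Y$ separately and use $\|\V^0_Y\|_{j_*+1}\le L^C\eta^4$. The value of $F^0$ is estimated in the same way after interpolating in the strength of $\V_Y$.

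Shifting $\zeta$ by $v$ tilts the law of $y$ by $\exp(\kappa^{1/2}\langle T^{-1}v,\omega\rangle)$. So the derivatives of $W$ are differences of cumulants of this linear statistic, taken with and without the weight $\mathcal H$. The potential of $\omega$ has Hessian at least $\frac12$. Hence linear statistics are sub-Gaussian about their means, with twice the Gaussian variance \cite[Section~5.1]{Le01}. A weight between $e^{-L^C}$ and $e^{L^C}$ increases the resulting bound on the $j$-th moment by at most $L^{Cj}$. This proves the third assertion.

Finally, we use the Landau--Kolmogorov inequality along lines: for every $\delta>0$,
\[
\sup|\nabla^{j_*}W|\lesssim\delta^{-1}\sup|\nabla^{j_*-1}W|+\delta^{4j_*}\sup|\nabla^{5j_*}W| .
\]
The choice $\delta=\kappa^{-2/3}$ completes the fourth assertion.
\end{proof}

\subsection{The Renormalization Step via a Positive Expansion}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
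\emph{Step 1: light clusters.} Group the blocks which contain marks into $10r_1$-connected clusters. A cluster is \emph{light} if it has at most $w$ blocks and its $\nu_x$ sum to at most $\sqrt L$. The blocks of all other clusters are \emph{heavy}. For a light cluster $i$, let $\mathsf N_i$ be the union of the blocks within distance $1$ of it, and put
\[
\Xi_i=\sum_{X\subset\mathsf N_i}K(X),\qquad0\le\log\Xi_i\le1+\sum_{x\in\mathsf N_i}\nu_x .
\]
Let $\Xi_i^X$ be the same sum over sets at distance greater than $r$ from $X$. We sum over those $r$-components of the polymer configuration which avoid $\Bad$ and lie in some $\mathsf N_i$. This gives
\[
\sum_{X\supset\Bad}K(X)=\prod_i\Xi_i\sum_{X\supset\Bad}\tilde K(X),
\]
where $\tilde K(X)=K(X)\prod_i\Xi^X_i/\Xi_i$ if $X$ has no such component, and $\tilde K(X)=0$ otherwise. A remaining component which contains a mark of cluster $i$ either meets $\Bad$ or has at least $L/r$ points in $\mathsf N_i$. So $\tilde K$ has site bounds $e^{-w/2}$, multiplied by $e^{L}$ at bad sites and by $e^{\nu_x}$ in heavy blocks.

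\emph{Step 2: a product reference measure.} Let $\omega^*$ be the result of $100d$ iterations, started at $0$, of the map $\omega\mapsto-\kappa^{1/2}T\sum_z\nabla\V_z(\zeta+\kappa^{-1/2}T\omega)$. This map contracts the maximum norm by $L^C\eta^2$. So $|\omega^*_x|\le\kappa^{1/2}L^C\eta^3$, and $\omega^*$ is a fixed point up to an error $\eta^2$. With $\hat\omega=\omega-\omega^*$, Taylor's formula gives
\[
\tfrac12|\omega|^2+\kappa\sum_z\V_z(y)=\sum_ze_z(\phi')+\tfrac12|\hat\omega|^2+\sum_z\varrho_z,\qquad|\varrho_z|\le L^C\eta^2\Big(1+\sum_{x\text{ near }z}\hat\omega_x^2\Big).
\]
Here $e_z$, $\varrho_z$ and the last sum have range $r_1$.

Call $x$ \emph{large} if $|\hat\omega_x|>\eta^{-1/4}$; huge sites are large. The reference measure is the standard Gaussian measure for $\hat\omega$, weighted by $\prod_i\Xi_i$. It is a product measure if the variables within distance $r_1$ of a light cluster count as one variable. We normalize each factor so that its configurations without large sites have mass one. This produces local factors $\mathsf z_i(\phi')\ge1$ and a constant.

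\emph{Step 3: the expansion.} Sum over the set of large sites, and let $\cZ$ consist of $\Bad'$ and the blocks which contain large sites. For $\dist(z,\cZ)>r_1$ we have $|\varrho_z|\le\eta$ and $\kappa|\Delta_z|\le e^{-2w^2}$. After extracting constants, we write $e^{-\varrho_z}\propto1+d_z$ and $e^{-\kappa\Delta_z}\propto1+\tilde d_z$, with $0\le d_z\le3\eta$ and $0\le\tilde d_z\le3e^{-2w^2}$. We expand the products over these blocks.

Consider a term of the expansion with polymer configuration $X_f$ for $\tilde K$. Let $\cD$ consist of $\cZ$, the blocks with a factor $\tilde d_z$, and the heavy blocks met by $X_f$. Let $X$ consist of the blocks with a factor $d_z$ and the other blocks met by $X_f$. Define $z(X,\cD)$ as the integral of all terms with given $(X,\cD)$. To make this definition local, we adopt three conventions.
\begin{enumerate}
\item In the definition of $\cZ$, we replace $\Bad'$ by $\Bad'\cap\cD$.
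\item We require $X_f$ to contain the bad sites within distance $r_1$ of $\cZ$ and no other bad site.
\item We set $z(X,\cD)=0$ if a point of $\Bad'\setminus\cD$ lies within distance $w^6$ of $\cD$.
\end{enumerate}
These conventions change nothing when $\cD\supset\Bad'$. The weights are nonnegative, local and factorize at range $w^6$. By \eqref{eq:split},
\begin{equation}\label{eq:expansion}
\rho'(\phi')\propto\exp\Big(-\kappa'\sum_zu'_z+\sum_z\big(\kappa\V^0_z(\zeta)-e_z\big)\Big)\prod_i\mathsf z_i\sum_{\cD\supset\Bad'}\sum_Xz(X,\cD).
\end{equation}

We now bound the unexpanded factors. Let $\cZ_1$ consist of the blocks of $\cZ$ which are in $\Bad'$ or contain a huge site. Apply Lemma~\ref{lem:stab} to $\cZ_1$, with $\omega$ set to zero beyond distance $2r_1$. This does not alter $\Delta_z$ within distance $r_1$ of $\cZ_1$, and all other $\Delta_z$ involved are tiny. Replacing $\omega$ by $\hat\omega$ costs half of the gain $L^{-4}|\omega|^2$ and a term $\kappa L^C\eta^6|\cZ_1|$. Each block of $\cZ_1$ gains $\kappa\lambda'\eta'^4$ or $\kappa L^{-5}\eta^{5/2}$, which dominates the error $\kappa L^C\eta^{4.05}$. Together with the bound on $\varrho_z$, we obtain
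\[
-\sum_{\dist(z,\cZ)\le r_1}(\varrho_z+\kappa\Delta_z)\le\big(\tfrac12-L^{-5}\big)\sum_{\dist(x,\cZ)\le2r_1}\hat\omega_x^2-\tfrac12\kappa\lambda'\eta'^4|\Bad'\cap\cZ|+L^C|\cZ| .
\]
The Gaussian integrals near $\cZ$, the weights $\Xi_i$ there, the factors $e^L$ at bad sites and the choice of the large sites together cost $e^{L^C|\cZ|}$. Each large site gains $\exp(-L^{-6}\eta^{-1/2})$, which is far more.

Hence Lemma~\ref{lem:extract} applies with $\vartheta=10\eta$. We may take $p_z=e^{-w^2}$, or $p_z=4\exp(\sum_{B_z}\nu_x)$ if $z$ is heavy, with a further factor $e^{-\kappa\lambda'\eta'^4/4}$ for $z\in\Bad'$. It gives a gas $K_1$ of range $20w^8$ and the exponent $-\mathsf F$, where
\[
\mathsf F=\sum_ze_z-\sum_i\log\mathsf z_i-\sum_{|S|\le w^2}I_S .
\]

\emph{Step 4: the new local terms.} For a set $Y$ of blocks, let
\[
\mathcal H_Y=\prod_{i\subset Y}\Xi_i\;\sum_X\tilde K(X),
\]
where $X$ runs over the sets which avoid $\Bad$ and lie in the non-heavy blocks of $Y$. Put $F(Y)=F^0(Y)-\log\langle\mathcal H_Y\rangle$. The construction of the weights $z(X,\emptyset)$ applies equally to the integrand $e^{-\kappa\V_Y}\mathcal H_Y$. It yields an exponent $\mathsf F(Y)$, which equals $\mathsf F$ when $Y$ is the whole torus.

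The increment $\mathsf F(Y\cup\{z\})-\mathsf F(Y)$ depends only on the part of $Y$ within distance $w^9$ of $z$. For $Y$ inside this ball, it differs from $F(Y\cup\{z\})-F(Y)$ by at most $e^{-2w^2}$. Indeed, there are only two differences. The terms $I_S$ with $|S|>w^2$ near $Y$ have been omitted. Also, large sites near $Y$ have been excluded, and by the sub-Gaussian bound they have probability at most $\exp(L^C-c\eta^{-1/2})$.

Let $F_z$ be the average of $F(Y\cup\{z\})-F(Y)$ over all linear orders of the ball, where $Y$ is the set of predecessors of $z$. Telescoping along a uniformly random order of the torus shows that $\mathsf F=\sum_zF_z$, up to a constant and local terms of size $e^{-2w^2}$. We move these terms into the gas.

Split $F_z=F^0_z+W_z$ according to the two summands of $F(Y)$, and put $U_z=F^0_z-\kappa\V^0_z(\zeta)$. By Lemma~\ref{lem:smooth}, $U_z$ and $W_z$ are smooth and bounded by $\kappa L^C\eta^5$. We evaluate them at $\phi'^\flat$ instead of $\phi'$. The difference vanishes away from $\Bad'$, so we include it in the gas by (b). It is dominated by the factors $e^{-\kappa\lambda'\eta'^4/4}$. We also subtract the values at $\phi'=0$.

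Each resulting term $U_z$ or $W_z$ is put into $\kappa'R'_z$ if its norm is at most $\kappa'\eta'^5/2$. Otherwise it is moved into the gas, and we add $2w'$ plus twice its supremum norm to $\nu'_z$. For a heavy block we also add $2w'+\sum_{B_z}\nu_x$. The site bounds are now at most $e^{-w'+\nu'_z}$, all ranges are at most $r'$, and
\[
\nu'_z\le L^d(\ell^d-\ell^{d-1})+\kappa\le\ell'^d-\ell'^{d-1}.
\]
Thus $\rho'$ is regular.
\end{proof}

We record one consequence of Step 3. Suppose that $\TT_{k+1}$ has at most $L^{2d}$ sites, that there are no marks, and that $\Bad'=\emptyset$. Then the terms with $\cD\ne\emptyset$ have relative weight at most $e^{-w}$ in \eqref{eq:expansion}. They include all configurations with a large site. On the other configurations, $\kappa\sum_z\Delta_z$ and $\log\sum_XK(X)$ are $O(L^Ce^{-w})$. So, with $Y=\TT_{k+1}$,
\begin{equation}\label{eq:TV}
\text{the conditional law of $y$ given $\phi'$ is within $e^{-w/2}$ of $\langle\cdot\rangle$ in total variation.}
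\end{equation}

\subsection{Control of the Disorder by a Multiscale Argument}\label{sec:marks}

We say that a mark is \emph{born} at $z$ if $U_z$ is moved into the gas.

\begin{lemma}\label{lem:birth}
A mark is born at a given site with probability at most $e^{-w}$.
\end{lemma}

\begin{proof}
The map $\phi'\mapsto\zeta(\phi'^\flat)$ has norm $\lesssim\eta'/L$. Each derivative in $\phi'$ of a function of $\zeta$ gains a factor $C/L$. Using the first bound of Lemma~\ref{lem:smooth}(2) for derivatives of order below $j_*$, and the second for order $j_*$, we find
\[
\Big\|\frac{U_z}{\kappa'}-L^{4-d}\sum_{x\in B_z}\tilde R_x\big(\zeta(\phi'^\flat)\big)\Big\|\le L^C\eta^6+L^{5-j_*}\eta^5 .
\]
Expand $\tilde R_x$ to fourth order at $0$. The remainders contribute at most $r^CL^4(\eta'/L)^5$.

Next consider the expectation of the Taylor polynomial. Its odd terms vanish. Its quartic term vanishes on constants. By the bound on $\nabla\zeta$ in Lemma~\ref{lem:gauss}, that term contributes at most $r^C\eta\,\eta'^4/L$. The quadratic term is $\tilde{\mathsf B}_x$, a form in the gradient which vanishes on affine fields. By the bounds on $\nabla\zeta$ and $\nabla^2\zeta$, it contributes at most $r^C\eta^3\eta'^2L^{-1/2}$. Since $\eta=L^{1/10}\eta'$, all bounds so far are at most $r^CL^{-1/5}\eta'^5$.

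It remains to bound the centered part. A Taylor coefficient of order $1\le j\le4$ in $\phi'$ is a sum of $L^d$ terms of size at most $L^{4-d}r^C\eta^{5-j}L^{-j}$. These terms split into $r^C$ independent families. By Hoeffding's inequality, outside an event of probability $e^{-w}$, all centered coefficients together contribute at most
\begin{equation}\label{eq:six}
r^CL^{3-d/2}\eta^4\eta'\le r^CL^{-1/10}\eta'^5 ,
\end{equation}
because $d\ge7$.
\end{proof}

\begin{proposition}\label{prop:marks}
Fix $\mathsf p<\infty$ and let $N$ be large. At every level reached by Propositions~\ref{prop:init} and~\ref{prop:step}, a site is marked with probability at most $\ell^{-\mathsf p}$.
\end{proposition}

\begin{proof}
If there is no mark near $z$, then $|\log\mathcal H_Y|\le e^{-w/3}$, and $W_z$ is not moved, by Lemma~\ref{lem:smooth}(3). So a new mark is either born or lies within distance $2w^9$ of a marked block.

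We claim that there is an integer $k_*$, depending only on $\alpha$ and $d$, such that the following holds for every fixed $\mathsf k$ and large $N$. Consider the ball of radius $\ell_{k+k_*}^2$ in the original lattice about a site $z\in\TT_{k+k_*}$. Suppose that its level-$k$ marks are covered by $\mathsf k$ balls of radius $3r_k$, and that no mark is born in it during the next $k_*$ steps. Then $z$ is unmarked.

By locality, we may ignore the boundary of the ball. At each later level $j$, the marks are covered by $\mathsf k$ balls of radius $3r_j$, so they occupy fewer than $w_j$ blocks. The supremum norm of $W_z$ is at most a constant times one plus the total of the $\nu_x$. This total therefore grows by at most $r_j^C$ in each step, and it stays below $\ell_k^{d+1}$. After a bounded number of steps, say from level $j_1$ on, we have $\sqrt{L_j}\ge\ell_k^{d+1}$ and all clusters are light.

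Beyond level $j_1$, every mark comes from a term $W_x$ which was moved in the preceding step. Let $D_j\ge1/\eta_j$ be such that these terms satisfy $|\nabla^iW_x|\le D_j^i$ for $1\le i<j_*$. By Lemma~\ref{lem:smooth}(3) we may take $D_{j_1+1}=\kappa_{j_1}$. By the formula in (a), if there is no bad site near $Y$, then
\[
\log\mathcal H_Y=\mathrm{const}-\sum_xW_x+O(L^Ce^{-w/2}),
\]
where the sum runs over the moved terms in the clusters contained in $Y$. For the background $\zeta(\phi'^\flat)$, a bad site requires a huge site, and this has probability less than $e^{-\sqrt\kappa}$. Parts 3 and 4 of Lemma~\ref{lem:smooth} therefore allow
\[
D_{j+1}=\max\big(r_j^CD_j/L_j,\;C/\eta_{j+1}\big).
\]
After a bounded number of further steps we have $D_j\le C/\eta_j$. Part 4 then gives $\|W_z\|\le r^C\kappa^{2/3}\le\kappa'\eta'^5/2$, so no term is moved. This proves the claim.

Let $\pi_k$ be the probability of a mark at level $k$. Put $\theta=(1+\alpha)^{k_*}$ and $\mathsf k=\lceil3\theta\rceil$, and assume without loss that $\mathsf p\ge5d\theta$. If the covering fails, the ball contains $\mathsf k$ marked sites at mutual distance greater than $2r_k+1$, and these events are independent. Hence
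\[
\pi_{k+k_*}\le\big(C\ell_k^{2d\theta}\pi_k\big)^{\mathsf k}+Ck_*\ell_k^{2d\theta}e^{-w_k}.
\]
Since $\ell_{k+k_*}\le\ell_k^\theta$, the bound $\pi_k\le\ell_k^{-\mathsf p}$ passes from $k$ to $k+k_*$. For $k<k_*$ it follows from a union bound over initial marks and births.
\end{proof}

\subsection{The Critical Temperature via Linearization}\label{sec:tune}

Our construction uses sharp thresholds, so $\mu_k$ need not be continuous in $\beta$. The densities $\rho_k$ are smooth in $\beta$, however, because \eqref{eq:block} does not involve $\beta$. In this subsection $\TT_k$ has side $L_k$ or $L_kL_{k+1}$. For $|\phi|\le\eta$ put
\[
\mathsf H_k(\phi)=-\kappa^{-1}\log\frac{\rho_k(\phi)}{\rho_k(0)},\qquad P_k=\sum_x(u_x+R_x).
\]
If $\rho_k$ is regular and has no marks, then $|\mathsf H_k-P_k|\le e^{-w/2}$. For every realization of the disorder,
\begin{equation}\label{eq:crude}
|\partial_\beta^j\mathsf H_k|\le\ell^{C_0}\qquad(j=0,1,2),
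\end{equation}
with $C_0\ge d$ depending only on $d$. Indeed, the $\beta$-derivatives of $\log\rho_0(\psi)$ are $O(N|\TT|+N|\psi|^2)$. Moreover, $\rho_0(\psi)\le e^{CN|\TT|-cN|\psi|^2}$ and $\rho_k(\phi)\ge e^{-\ell^C}$. So the conditional moments of $|\psi|^2$ given $\phi$ are bounded by powers of $\ell$. We use Proposition~\ref{prop:marks} with $\mathsf p=1000C_0$.

On the torus of side $L_k$, define smooth functions $\hat\mu_k(\beta)$ and $\hat g_k(\beta)$ by requiring that
\[
|\TT_k|^{-1}\,\E\,\mathsf H_k(\phi\equiv m)=\tfrac12\hat\mu_km^2+\hat g_km^4\qquad\text{for }m=\eta/2\text{ and }m=\eta/4 .
\]
Whenever the flow reaches level $k$, we have
\begin{equation}\label{eq:hat}
\hat\mu_k=\mu_k+O(\eta^3),\qquad\hat g_k=g_k+O(\eta).
\end{equation}
Let $I_{-1}=\{\beta:|\mu_0|\le2\eta_0^{2.1}\}$ and $I_k=\{\beta\in I_{k-1}:|\hat\mu_k|\le\eta_k^{2.1}\}$. Put $\gamma_k=-n_k^{-2}\partial_\beta\hat\mu_k$.

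\begin{proposition}\label{prop:tune}
For $\beta\in I_{k-1}$ the density $\rho_k$ is regular with $|\mu_k|\le\eta_k^{2.05}$. We have $\gamma_0=-\partial_\beta\mu_0+O(\eta_0)\in[\frac12,2]$, and $\gamma_{k+1}=\gamma_k(1+O(L_k^{-1/3}))$ on $I_k$. Each $I_k$ is an interval at whose endpoints $\hat\mu_k=\pm\eta_k^{2.1}$.
\end{proposition}

\begin{proof}
We argue by induction. The first and last claims follow from the claim on $\gamma_k$, together with \eqref{eq:flow} and \eqref{eq:hat}.

For a function $F$ of the field, let $[F]_x$ be the average of $F(\phi1_{\le x})-F(\phi1_{<x})$ over all linear orders of the torus. Then $\sum_x[F]_x=F-F(0)$, and $[F]_x=0$ if $F$ does not depend on $\phi_x$. Let $\delta=\pm\ell^{-100C_0}$, with the sign chosen so that $\beta+\delta\in I_{k-1}$. Define
\[
\dot P_x=\delta^{-1}\big[P_k(\beta+\delta)-P_k(\beta)\big]_x,\qquad\dot\mu=\partial_m^2\,\E\dot P_x(\phi\equiv m)\big|_{m=0}.
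\]
The terms $\dot P_x$ are covariant and local in the field and in the disorder. If neither temperature has a mark, then \eqref{eq:crude} gives
\begin{equation}\label{eq:dq}
\dot P_x=[\partial_\beta\mathsf H_k]_x+O(\ell^{C_0}|\delta|).
\end{equation}
Let $\|F\|_*$ be the $L^2$-norm over the disorder of $\|F\|_{10d}$, with the supremum restricted to $|\phi|\le\eta/2$. We add to the induction the bounds
\begin{equation}\label{eq:cone}
\|\dot P_x\|_*\le L^{1/10}\eta^2|\dot\mu|,\qquad\partial_\beta\hat\mu=\dot\mu\,\big(1+O(L^{-1/3})\big).
\end{equation}
At level $0$ they follow from the formulas in the proof of Proposition~\ref{prop:init}.

For the inductive step, note that $\partial_\beta\log\rho'(\phi')$ is the conditional expectation of $\partial_\beta\log\rho(y)$. Suppose that there are no marks at either level for the temperatures involved. Then \eqref{eq:TV}, \eqref{eq:dq} and the conditional moment bounds give
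\begin{equation}\label{eq:lin}
\dot P'_z=L^{4-d}\Big[\Big\langle\sum_x\dot P_x\Big\rangle\Big]_z+O(\ell^{2C_0}|\delta|)\qquad\text{for }|\phi'|\le\eta' .
\end{equation}
Here the argument of $\dot P_x$ is truncated at $\eta/4$. Both sides have $\|\cdot\|_{j_*-1}$-norm at most $L^C/|\delta'|$. By the Landau--Kolmogorov inequality, the first $10d$ derivatives of the error are $O(|\delta|^{1/2})$. The event that there are marks contributes less than this, by the choice of $\mathsf p$. So \eqref{eq:lin} holds in $\|\cdot\|_*$ with error $O(|\delta|^{1/2})$.

By Lemma~\ref{lem:smooth}(1), replacing $\langle\dot P_x\rangle$ by $\dot P_x(\zeta)$ costs at most $(L^C\eta^2+L^{-d})\|\dot P_x\|_*$. Here we used the gain $(C/L)^{10d}$ in the top derivative. Now only $r^CL^d$ sites $x$ contribute to $[\,\cdot\,]_z$. Expand $\dot P_x$ to second order.
\begin{enumerate}
\item The remainders contribute at most $r^CL\|\dot P_x\|_*$.
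\item The centered Taylor terms contribute at most $r^CL^{3-d/2}\|\dot P_x\|_*$, by the finite range of dependence.
\item The mean linear term vanishes. The mean quadratic term is $\frac12\dot\mu\zeta_x^2$ plus terms which contain a gradient of $\zeta$. The latter contribute at most $r^CL\|\dot P_x\|_*$.
\end{enumerate}
Altogether, by \eqref{eq:cone},
\[
\Big\|\dot P'_z-\tfrac12L^{4-d}\dot\mu\Big[\sum_x\zeta_x^2\Big]_z\Big\|_*\le r^CL^{1.3}\eta'^2|\dot\mu| .
\]
The main term has norm at most $r^CL^2\eta'^2|\dot\mu|$, and it equals $\frac12L^2\dot\mu m^2$ at $\phi'\equiv m$. Hence both $\dot\mu'$ and, by \eqref{eq:dq}, $\partial_\beta\hat\mu'$ equal $L^2\dot\mu\,(1+O(L^{-1/2}))$. This gives \eqref{eq:cone} at the next level, and the claim on $\gamma_{k+1}$.
\end{proof}

\subsection{Conclusion}

The intervals $I_k$ are nested and have length of order $\eta_k^{2.1}n_k^{-2}$. They shrink to a point $\beta_c$, at which the flow continues forever. Reading \eqref{eq:flow} backwards gives $|\mu_k(\beta_c)|\le r_k^C\eta_k^3$. The limits
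\[
a_c=\lim_{k\to\infty}\gamma_k(\beta_c),\qquad g_c=\lim_{k\to\infty}g_k(\beta_c)
\]
exist and are positive. It remains to read off the pressure from a regular density. Let $\mathcal L_k(\mathsf h)=\max_m(\mathsf hm-\frac12\mu_km^2-g_km^4)$.

\begin{lemma}\label{lem:pressure}
If $\beta\in I_k$ and $|n_k^3h|\le\eta_k^{3.2}$, then
\[
p(\beta,h)-p(\beta,0)=n_k^{-4}\big(\mathcal L_k(n_k^3h)-\mathcal L_k(0)+O(\eta_k^5)\big).
\]
\end{lemma}

\begin{proof}
We use tori whose sides are large multiples of $n_k$, and put $\mathsf h=n_k^3h$. By \eqref{eq:HS} and \eqref{eq:block}, the ratio of the partition functions at $h$ and at $0$ equals
\[
e^{O(\kappa\mathsf h^2|\TT_k|)}\int\rho_k\,e^{\kappa\mathsf h\sum_x\phi_x}\,d\phi\Big/\int\rho_k\,d\phi .
\]
We insert the representation of Definition~\ref{def:reg} in both integrals.

For a lower bound, keep only $X=\emptyset$ and restrict each $\phi_x$ to within $1/\kappa$ of a maximizer in $\mathcal L_k(\mathsf h)$. This maximizer is much smaller than $\eta$.

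For an upper bound, Lemma~\ref{lem:gauss} gives $\mathsf h(\phi_x-f^1_x)-\frac Z2q_x\lesssim\mathsf h^2$. By the definition of $f^j_x$, it follows that $\mathsf h\phi_x-u_x\le\mathcal L_k(\mathsf h)+C\mathsf h^2$ for $x\in G$. For the other sites,
\[
\sum_{x\notin G}|\mathsf h\phi_x|\le r^d\,\frac{|\mathsf h|}\eta\sum_{x\in\Bad}\phi_x^2\le\frac12\sum_{x\notin G}u_x ,
\]
and the remaining half of $u_x$ makes the integral converge. Finally, $\sum_XK(X)\le\prod_xe^{1+\nu_x}$, and $\E\nu_x\le1$ by Proposition~\ref{prop:marks}.

The expected logarithm of the integral is therefore $\kappa|\TT_k|(\mathcal L_k(\mathsf h)+O(\eta^5))$, up to a constant which cancels in the ratio. Since $\kappa|\TT_k|=n_k^{-4}N|\TT|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t,h$ and put $\beta=\beta_c+\varepsilon^2t$. Let $k$ be the first level with $n_k\varepsilon\ge\eta_k^{1.1}$. As $\varepsilon\downarrow0$ we have $k\to\infty$ and $n_k\varepsilon\le L_k^2\eta_k^{1.1}$. Hence $\beta\in I_k$ for small $\varepsilon$, and Lemma~\ref{lem:pressure} applies to the field $\varepsilon^3h$.

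For $j\le k$, we have $|\gamma_k-\gamma_j|\lesssim L_j^{-1/3}$ and $|g_k-\hat g_j|\le r_j^C\eta_j$ on $I_k$. For fixed $j$, the functions $\gamma_j$ and $\hat g_j$ are continuous. So $\gamma_k\to a_c$ and $g_k\to g_c$ uniformly on $I_k$. Integrating $\partial_\beta\hat\mu_k$ and using \eqref{eq:hat}, we obtain
\[
\mu_k(\beta)=-(n_k\varepsilon)^2\big(a_ct+o(1)\big).
\]
Now substitute $m\mapsto n_k\varepsilon m$ in Lemma~\ref{lem:pressure}. The error term is $O(\varepsilon^4\eta_k^{0.6})$, which proves \eqref{eq:main}.

The functions of $h$ on the left side of \eqref{eq:main} are convex, and $\mathcal L(t,\cdot)$ is differentiable for $h>0$. Their right derivatives therefore converge to the maximizer in $\mathcal L(t,h)$. This is the claim on the magnetization.
\end{proof}

\appendix

\section{Supplementary Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:quantum}]
Let $\mathcal W_x$ be independent white noises on $[0,1]$. For a path $\sigma$, let $\delta\sigma$ be $\sigma$ minus its time average, and put $\mathsf X_x=(\beta/N)^{1/2}(\Theta\mathcal W)_x(\delta\sigma)$. Then
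\[
\mathcal Q=\E_{\mathcal W}\prod_x\mathsf F_x,\qquad\mathsf F_x=\prod_{i=1}^N\langle e^{\mathsf X_x}\rangle_{x,i},
\]
where $\langle\cdot\rangle_{x,i}$ is the normalized one-qubit path measure. We set $z(X)=\E_{\mathcal W}\prod_{x\in X}(\mathsf F_x-1)$. Families of $\mathsf F_x$ at distance greater than $2$ are independent. This gives the factorization and, by H\"older's inequality, $|z(X)|\le\prod_{x\in X}\|\mathsf F_x-1\|_{L^p}$ with $p=3^d$.

On $\mathcal U$ the one-qubit partition function has modulus $\gtrsim e^{|\operatorname{Re}v|}$. So the variation of the complex path measure on non-constant paths is dominated by a fixed measure of mass $O(b_*^2)$. Invariance under time translations gives $\langle\mathsf X_x\rangle_{x,i}=0$. Also $|e^{\mathsf X}-1-\mathsf X|\le2(\cosh\mathsf Y-1)$, where $\mathsf Y$ is $\mathsf X$ with $\beta$ replaced by $2$. Hence
\[
|\mathsf F_x-1|\le\Big(\int e^{\mathsf Y_x}d\pi\Big)^N-1
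\]
for a flip-symmetric probability measure $\pi$ which gives mass $\epsilon=O(b_*^2)$ to non-constant paths. Integrating over $\mathcal W$ gives
\[
\|\mathsf F_x-1\|_{L^p}^p\le\E\,e^{\|\mathsf S\|^2/N}-1,
\]
where $\mathsf S$ is a sum of $pN$ independent copies of $\delta\sigma\in L^2[0,1]$ under $\pi$.

Bennett's inequality in Hilbert space \cite[Theorem~3.4]{Pi94} states that a sum of independent centered vectors of norm at most $1$ and total variance at most $\mathsf v$ has norm at least $u$ with probability at most $2e^{-\mathsf v\mathsf b(u/\mathsf v)}$, where $\mathsf b(u)=(1+u)\log(1+u)-u$. Since $\mathsf b(u)/u^2$ decreases and $\|\mathsf S\|\le pN$, the tail of $\|\mathsf S\|$ is at most $2\exp(-\epsilon\,\mathsf b(1/\epsilon)\,u^2/(pN))$. As $\epsilon\,\mathsf b(1/\epsilon)\to\infty$ for $\epsilon\to0$, the last display tends to zero uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
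Let $\Pi$ be the projection onto functions which are constant on cells. The minimizer solves
\[
\big(n^2(1-J)+a^{-1}\Pi\big)\Phi=a^{-1}\phi .
\]
The operator on the left is at least $c$, by the Poincar\'e inequality. Conjugating it by the exponential of a $(\theta/n)$-Lipschitz function changes its form by a relative amount $O(\theta)$. For small $\theta$, this Combes--Thomas argument bounds the root mean square of $\Phi$ on the cell $x$ by $C\sum_ye^{-c|x-y|}|\phi_y|$.

The equation can be rewritten as $-n^2\Delta\Phi=4da^{-1}(1+\Theta)^{-1}(\phi-\Pi\Phi)$, and $(1+\Theta)^{-1}$ has an exponentially decaying kernel. The interior estimates for the discrete Laplacian with bounded right side give the same bound for $|\Phi|$, $n|\nabla\Phi|$ and $n^2|\nabla^2\Phi|/\log(2n)$. Constants are reproduced, so we may subtract $\phi_x$. The lower bounds on $q_x$ follow from the Cauchy--Schwarz inequality along lattice paths. Truncation at distance $s$ changes $\Phi$ near the cell by $e^{-cs}$ times the size of $\phi$. This proves the first part.

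For the second part, minimize $\sum_zQ_z$ jointly over $y$ and $\Phi$, before truncation. For fixed $\Phi$, the optimal $y-\bar\Phi$ is constant on each block. Substituting it leaves $\frac Z2L^{d-4}$ times the functional of level $k+1$, with parameter $a'$, evaluated at $L\Phi$. So $\Phi=\Phi'/L$, and the optimal $y$ is
\[
\zeta_x=\frac1L\Big(\bar\Phi'_x+\frac a{a'L^2}\,(\phi'_z-\bar\Phi'_z)\Big),\qquad x\in B_z ,
\]
where the bars denote averages over the cells $x$ and $z$. The identities hold block by block, and the bounds follow from those on $\Phi'$. We truncate $\zeta$ at distance $s'$ in the same way as $q'_z$. All errors are tiny.

The bounds on $\mathcal A$ follow from the first part and the Poincar\'e inequality on blocks. Apply the Combes--Thomas argument at scale $L$ in the formula $\mathcal A^{-1/2}=\frac2\pi\int_0^\infty(\mathcal A+u^2)^{-1}du$. It gives $|\mathcal A^{-1/2}(x,y)|\lesssim Le^{-c|x-y|/L}$. We take for $T$ this kernel, cut off at distance $Ls'$.
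\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Take as polymers the $r_0$-connected sets, incompatible if they are within distance $r_0$. At most $(Cr_0^d)^j$ polymers of size $j$ contain a given site. Hence, for every polymer $S$,
\[
\sum_{S'\text{ incompatible with }S}|z(S',\emptyset)|\,e^{|S'|}\,\vartheta^{-|S'|/2}\le|S| .
\]
Under this condition, the Koteck\'y--Preiss theorem \cite{KP86} expands the logarithm into cluster terms. It also bounds by $|S|$ the sum of their absolute values, weighted by $\vartheta^{-(\text{total size})/2}$, over all clusters incompatible with $S$. Grouping the clusters by their union proves the first part.

For the second part, let $X_1$ be the part of $X$ which lies in $r_0$-components of $X\cup\cD$ meeting $\cD$. Summing over the rest of $X$ gives $\exp(\sum_SI_S1_{S\text{ far}})$, where far means at distance greater than $r_0$ from $X_1\cup\cD$. We extract $\exp(\sum_{|S|\le w^2}I_S)$. This leaves a positive local correction which is at most $2^{|X_1|+|\cD|}$. For $|S|>w^2$ we write
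\[
e^{I_S1_{S\text{ far}}}=e^{-\vartheta^{|S|/2}}(1+i_S),\qquad0\le i_S\le3\vartheta^{|S|/2},
\]
and expand the product. Let $X_2$ be the union of $X_1$ and the selected sets $S$. All terms are nonnegative. Those with given $(X_2,\cD)$ sum to at most $\vartheta^{|X_2|/4}\prod_{x\in\cD}2p_x$.

In each component of $X_2\cup\cD$, consider the points at distance greater than $w^2r_0$ from the points of $\cD$ in that component. Choose a maximal $3w^2r_0$-separated subset of them, and divide the weight equally among all choices. Let $\mathsf n$ be the union of the chosen subsets. We define $K(X)$ as the total weight of all terms with $\cD\cup\mathsf n=X$ and $\cD\supset X\cap\mathcal B$.

Everything which enters such a term lies within distance $10w^2r_0$ of $X$. So $K$ is a gas, and the stated identity holds. By connectedness, each point of $\mathsf n$ accounts for $w^2$ distinct points of $X_2$. Each component of $X_2\cup\cD$ meets $X$, so $\sum_{X_2}\vartheta^{|X_2|/8}\le2^{|X|}$. This gives the site bounds $4p_x+2\vartheta^{w^2/8}1_{x\notin\mathcal B}$.
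\end{proof}

\end{document}
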